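\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}
\newtheorem*{problem}{Open Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\won}{{\boldsymbol 1}}

\begin{document}

\title[Balanced excited random walks]
{Balanced excited random walks are transient in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

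\maketitle

\begin{center}\begin{quote}
{\footnotesize {\sc Abstract}. We consider excited random walks on $\Z^d$, $d\geq 3$,
in i.i.d.\ stacks of cookies which are uniformly elliptic and have no drift.
The stacks may be infinite, and the cookies within a stack may depend on each
other in any way. We prove that every such walk is transient, which settles the
case $d\geq 3$ of a problem of Kosygina and Zerner. The walk escapes at rate
$n^{1/2+o(1)}$ and satisfies a quenched invariance principle.
}\vspace*{5mm}
\end{quote}
\end{center}

\section{Introduction}
We begin with a special case in which the difficulty is already visible.

\begin{ex}\label{three}
{\rm Fix $0<\eps<1/2$ and consider three step distributions $\mu_1,\mu_2,\mu_3$
on $\Z^3$. Under $\mu_j$ the walker moves along the $j$-th axis with probability
$1-\eps$ and along each of the other two axes with probability $\eps/2$. The
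step has length one and a fair coin decides its sign. A walker who selects one of
these distributions before each step is a martingale, however the selection is
made. This does not force transience. If the walker always selects the axis of its
largest coordinate in absolute value, and $\eps$ is small, then it is recurrent,
as shown by Peres, Popov and Sousi \cite{pps}.

Now let the walker use $\mu_1$ on its first visit to a site, $\mu_2$ on the second,
$\mu_3$ on the third, $\mu_1$ again on the fourth, and so on. We shall see that this
walk is transient for every $\eps$ (Theorem \ref{main}) and that it scales to a
Brownian motion (Theorem \ref{clt}). Both statements remain true if the cyclic order
is replaced by an arbitrary infinite sequence, or if the sites receive independent
copies of an arbitrary random sequence.
}\hfill $\Box$
\end{ex}

The general model is the following. Let $\U:=\{\pm e_1,\ldots,\pm e_d\}$ be the
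set of unit vectors in $\Z^d$ and fix $0<\ka\leq 1/(2d)$. A \textit{balanced cookie}
is an element of
\[
\M:=\Big\{q:\U\to[\ka,1]\ \Big|\ \sum_{e\in\U}q(e)=1,\ q(e)=q(-e)\ \mbox{for all }e\in\U\Big\}.
\]
An environment $\om\in(\M^{\N})^{\Z^d}$ assigns to each site $z$ a stack
$\om(z)=(\om(z,i,\cdot))_{i\geq 1}$ of such cookies. The excited random walk (ERW)
in $\om$ is the process $(X_n)_{n\geq 0}$ with $X_0=0$ and
\[
P_{0,\om}[X_{n+1}=X_n+e\mid X_0,\ldots,X_n]
=\om\left(X_n,\#\{m\leq n\mid X_m=X_n\},e\right).
\]
The environment is drawn from a measure $\PP$ with expectation $\EE$, and
$P_0[\cdot]:=\EE[P_{0,\om}[\cdot]]$ is the annealed law. Our standing assumption is
\begin{equation}\label{iid}
\mbox{$d\geq 3$, and the stacks $\om(z)$, $z\in\Z^d$, are i.i.d.\ under $\PP$.}
\end{equation}
Nothing is assum about the joint law of the cookies within one stack. In
particular, the stack may be deterministic, and the excitement need never wear off.

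If all cookies in each stack coincide then the ERW is a random walk in a balanced
random environment (RWRE). For stationary, ergodic and uniformly elliptic
environments of this kind Lawler \cite{law} proved an invariance principle. Such a
walk is recurrent for $d=2$ and transient for $d\geq 3$, see
\cite[Theorem 3.3.22]{zei}, and see Guo and Zeitouni \cite{gz} for results without
uniform ellipticity. Whether this dichotomy persists for ERW in i.i.d.,
uniformly elliptic, balanced environments is one of the problems in the survey of
Kosygina and Zerner \cite[Section 3]{kz}. The arguments for RWRE rest on the Markov
property and on a Harnack inequality, neither of which is available for ERW.
Theorem \ref{main} answers the question for all $d\geq 3$. The planar case is not
treated here.

The earlier transience results for balanced ERW which we know of restrict the
cookies. It is shown in \cite{pps} that any adapted choice among several centered,
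fully dimensional step laws gives a transient walk if their covariance matrices
satisfy a trace condition, and that in $\Z^3$ this is always so for two laws. By
Example \ref{three} no such statement holds for three laws. Thus even two
cookies per site in $\Z^3$, followed by simple random walk, are in general beyond
this method. Benjamini, Kozma and Schapira \cite{bks} and Peres, Schapira and Sousi
\cite{pss} proved transience for two particular once-excited walks, on $\Z^4$ and
$\Z^3$ respectively. These walks are not elliptic and are not covered by our
theorem. For recent recurrence results in the plane see Qin \cite{qin}.

Our method shares two ingredients with Zerner's treatment of multi-excited walks on $\Z$ \cite{zer}.
There, optional stopping determines how much drift the walker must consume in order
to advance by a given distance \cite[Lemma 2]{zer}. Moreover, what happens beyond a
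record level does not depend on what happened before \cite[Lemma 3]{zer}. Together
with stationarity, these two facts determine the consumption per site. A balanced
walker consumes no drift, but it does consume variance, in each of the $d$
coordinates. We apply two analogous facts to this consumption and find that the
proportions in which it is shared among the coordinates cannot be influenced by the
past. This is what the recurrent walker in Example \ref{three} would need to do.
The other main ingredient is the Aleksandrov--Bakelman--Pucci (ABP) argument, whose
use for balanced walks goes back to Lawler \cite{law} and Kuo and Trudinger \cite{kt}.
The general plan of studying a self-interacting walk at times when its past is thin
around it also appears in the work of Elboim and Kozma \cite{ek} on once-reinforced
walks. Unlike there, we have no small parameter.

The paper proceeds as follows. Section \ref{prelim} contains estimates which hold
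for any uniformly elliptic martingale, and ends with an outline of the proof
in Remark \ref{idea}. In Section \ref{fresh} we count excursions into unvisited
territory. In Section \ref{stat} we use this count to show that all stationary
regimes of the walk consume variance in the same proportions. Transience is deduced
in Section \ref{trans} and the invariance principle in Section \ref{inv}.

\section{Notation and Preliminaries}\label{prelim}
We write $x^j$ for the $j$-th coordinate of $x$, $|x|$ for its Euclidean norm and
$|x|_\infty$ for its maximum norm. For $B\subseteq\Z^d$ we let $B^{(s)}$ be the set
of sites within $|\cdot|_\infty$-distance $s$ of $B$. The letter $C$ denotes
positive finite constants which depend only on $d$ and $\ka$ and may change from
line to line.

First we average out the environment. Let $\W$ be the set of finite words in the
alphabet $\U$, including the empty word $\emptyset$. For $w=w_1\cdots w_k\in\W$ and
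$e\in\U$ set
\[
\pi(w):=\EE\Big[\prod_{i=1}^k\om(0,i,w_i)\Big]>0\qquad\mbox{and}\qquad
p(w,e):=\frac{\pi(we)}{\pi(w)}.
\]
Being a weighted average of cookies, $p(w,\cdot)$ belongs to $\M$. By (\ref{iid}) the
$P_0$-probability of a finite path is $\prod_z\pi(w_z)$, where the word $w_z$ lists
the steps by which the path has left $z$. Hence under $P_0$ each step is drawn from
$p(w,\cdot)$, where $w$ lists the earlier departures from the current site.

We need to start this dynamics from an arbitrary past. Give $S:=\W^{\Z^d}$ the
product of the discrete topologies, which makes it a Polish space. For $\zeta\in S$
let $P^\zeta$, with expectation $E^\zeta$, be the law of the following process.
Initially each site $z$ carries the word $\zeta(z)$ and $X_0=0$. At each time the
walker reads the word $w$ at its position, draws $e$ from $p(w,\cdot)$, appends $e$
to $w$ and moves by $e$. Let $\zeta_n(z)$ be the word at $X_n+z$ at time $n$, and let
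$\F_n:=\si(\zeta_0,X_0,\ldots,X_n)$. Then $(\zeta_n)_n$ is a Markov chain. Given
$\F_\si$, for a finite stopping time $\si$, the process
$(X_{\si+n}-X_\si,\zeta_{\si+n})_n$ has law $P^{\zeta_\si}$. If all words are
initially empty then we write $P^\emptyset$. The walk has the same law under
$P^\emptyset$ as under $P_0$. The set of used sites is
\[V(\zeta):=\{z\in\Z^d\mid\zeta(z)\neq\emptyset\}.\]

The variance supplied by the current site, and the variance consumed before time
$n$, are the vectors
\[
a(\zeta):=\big(2p(\zeta(0),e_j)\big)_{j=1}^d\qquad\mbox{and}\qquad
A_n:=\sum_{m<n}a(\zeta_m).
\]
The function $a$ is continuous and takes values in the compact convex set
$\Delta:=\{b\in[2\ka,1]^d\mid b^1+\cdots+b^d=1\}$. Under every $P^\zeta$,
\begin{equation}\label{mart}
X_n^j,\quad (X_n^j)^2-A_n^j,\quad X_n^iX_n^j\ (i\neq j),\quad |X_n|^2-n
\quad\mbox{are martingales.}
\end{equation}
In particular, by Doob's inequality, for all stopping times $\si$ and $s>0$,
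\begin{equation}\label{doob}
P^\zeta\Big[\sup_{m\leq\si}|X_m|\geq s\Big]\leq E^\zeta[\si]/s^2.
\end{equation}

\begin{lemma}\label{cover}
Let $s,n\in\N$, $\si_0:=0$ and $\si_{i+1}:=\inf\{m>\si_i\mid |X_m-X_{\si_i}|\geq s\}$.
Then for all $\zeta\in S$,
\[E^\zeta[\#\{i\geq 0\mid\si_i\leq n\}]\leq 1+n/s^2.\]
Consequently, $E^\zeta\big[\#\{X_0,\ldots,X_n\}^{(s)}\big]\leq Cns^{d-2}$ if $n\geq s^2$.
\end{lemma}
\begin{proof}
By (\ref{mart}), $\sum_{i}E^\zeta[|X_{\si_{i+1}\wedge n}-X_{\si_i\wedge n}|^2]=n$,
and each $i$ with $\si_{i+1}\leq n$ contributes at least $s^2$ inside the
expectation. This gives the first claim. For the second note that
$\{X_0,\ldots,X_n\}^{(s)}$ is covered by the cubes $\{X_{\si_i}\}^{(2s)}$ with
$\si_i\leq n$.
\end{proof}

The next lemma is a discrete form of Krylov's estimate. We include the ABP proof
because our walk is not Markovian.

\begin{lemma}\label{abp}
For all $\zeta\in S$, $n\in\N$ and finite $B\subset\Z^d$,
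\[E^\zeta[\#\{m<n\mid X_m\in B\}]\leq C\sqrt n\,(\#B)^{1/d}.\]
\end{lemma}
\begin{proof}
Let $s:=\lceil\sqrt n\,\rceil$. By Lemma \ref{cover} and the strong Markov property
it suffices to show, for all $\zeta$ and $B$, that
\begin{equation}\label{ball}
E^\zeta[\#\{m<\si_1\mid X_m\in B\}]\leq Cs(\#B)^{1/d}.
\end{equation}
Let $\Lambda:=\{x\in\Z^d\mid |x|<s\}$ and $\bar\Lambda:=\Lambda\cup(\Lambda+\U)$.
Define functions $u_k$, vanishing off $\Lambda$, by $u_0:=0$ and
\[u_{k+1}(x):=\won_B(x)+\max_{q\in\M}\sum_{e}q(e)u_k(x+e)\qquad(x\in\Lambda).\]
By induction, $u_k\leq u_{k+1}$ and $u_k(x)\leq(s+1)^2-|x|^2$ on $\bar\Lambda$.
Also by induction, $u_k(x)$ bounds, for every $\zeta$, the expected number of times
$m<k$ at which $x+X_m$ is in $B$ and has not yet left $\Lambda$. Hence
$u:=\lim_ku_k$ is finite, $u(0)$ bounds the left-hand side of (\ref{ball}), and
\begin{equation}\label{bell}
u(x)=\won_B(x)+\max_{q\in\M}\sum_{e}q(e)u(x+e)\qquad(x\in\Lambda).
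\end{equation}

Let $u^*:=\max u$, and let $h\in\R^d$ with $|h|<u^*/(2s+2)$. Since
$\bar\Lambda$ has diameter less than $2s+2$, the function $u(x)-h\cdot x$
attains its maximum over $\bar\Lambda$ at some $x\in\Lambda$. At this point the
numbers $g(e):=h\cdot e+u(x)-u(x+e)$, $e\in\U$, are nonnegative. If $q$ is a
maximizer in (\ref{bell}) then $\sum_eq(e)g(e)=\won_B(x)$, because $q$ is balanced.
Therefore $0\leq g(e_j)\leq\won_B(x)/\ka$ for all $j$. So $h$ lies in a cube of side
$\won_B(x)/\ka$ which is determined by $x$. These cubes have total volume at most
$\ka^{-d}\#B$ and cover the open ball of radius $u^*/(2s+2)$. This proves
$u^*\leq Cs(\#B)^{1/d}$.
\end{proof}

It follows that the walker is seldom close to its remote past. Set
\[\ga:=\frac12-\frac1d,\]
which is positive since $d\geq 3$.

\begin{lemma}\label{far}
Let $s,b,t\in\N$ with $b\geq s^2$, and let $V(\zeta)$ be finite. Then
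\begin{multline*}
\frac1t\sum_{n<t}P^\zeta\Big[X_n\in\big(V(\zeta)\cup\{X_m\mid 0\leq m\leq n-b\}\big)^{(s)}\Big]\\
\leq C\Big(\frac{s^2}{b}\Big)^{\ga}+Cs\Big(\frac{\#V(\zeta)}{t^{d/2}}\Big)^{1/d}.
\end{multline*}
\end{lemma}
\begin{proof}
Lemma \ref{abp} with $B=V(\zeta)^{(s)}$ accounts for the second term. Now fix
$i\geq 0$ and put $c:=2^ib$. Suppose that $|X_n-X_m|_\infty\leq s$ for some $m\geq 0$
with $c\leq n-m<2c$. If $jc\leq n<(j+1)c$ then $j\geq 1$ and $X_n$ belongs to
\[B_j:=\{X_m\mid (j-2)c\vee 0\leq m\leq jc\}^{(s)}.\]
This set is $\F_{jc}$-measurable, and $E^\zeta[\#B_j]\leq Ccs^{d-2}$ by Lemma
\ref{cover}. By Lemma \ref{abp}, applied at time $jc$, and Jensen's inequality, the
expected number of $n\in[jc,(j+1)c)$ with $X_n\in B_j$ is at most
\[C\sqrt c\,(cs^{d-2})^{1/d}=Cc\,(s^2/c)^\ga.\]
At most $t/c$ values of $j\geq 1$ satisfy $jc<t$. So the lags in $[c,2c)$ contribute
at most $C(s^2/c)^\ga$ to the average. Summation over $i$ completes the proof.
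\end{proof}

\begin{rem}\label{idea}
{\rm Here is the plan of the proof. By Lemma \ref{far} the walker usually has, on any
given scale $\ell$, an unvisited cube of size $\ell$ nearby. It has a fair chance to
cross this cube in direction $e_1$. Each time it sets a record in that direction it
begins an attempt to stay in unvisited territory, and the law of such an attempt does
not depend on the past. By optional stopping an attempt gains on average a distance
of order at most $\log\ell$, so that the crossing takes at least of the order
$\ell/\log\ell$ attempts. Each of them lasts for a time of order $\ell^2$ with
probability at least of order $1/\ell$. Hence a long attempt occurs with probability
at least of order $1/\log\ell$. (The logarithm reflects the scarcity of points of
increase of a random walk, see \cite{per}.)

Although this bound tends to zero, its sum over $\ell=2^k$ diverges. So in any
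stationary regime the walker makes infinitely many long attempts. By the ergodic
theorem, the proportions in which these attempts consume variance approach those of
the regime. But the attempts do not know the regime. Hence all regimes have the same
proportions, and the Lyapunov function of one fixed Brownian motion proves
transience.
}\hfill $\Box$
\end{rem}

\section{Attempts on Fresh Territory}\label{fresh}
Put $K:=\lceil 2/\sqrt\ka\,\rceil+1$. For integers $\ell\geq 2$ define
$t_\ell:=\lfloor\ell^2/2\rfloor$ and
\[
H_\ell:=\{z\in\Z^d\mid 0\leq z^1\leq 2\ell,\ |z^j|\leq K\ell\mbox{ for }j\geq 2\}.
\]
An \textit{attempt} on scale $\ell$ is the path up to the time
\[\tau:=t_\ell\wedge\inf\{n\geq 0\mid X_n\notin H_\ell\}\ \geq 1.\]
Its \textit{gain} is $\Gamma:=1+\max_{m<\tau}X_m^1$, and it is \textit{long} if
$\tau=t_\ell$. We call a time $n$ \textit{fresh} if $V(\zeta_n)\cap H_\ell=\emptyset$.
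Before time $\tau$ the walker reads only words in $H_\ell$. Therefore,
\begin{equation}\label{same}
\begin{array}{c}
\mbox{if $V(\zeta)\cap H_\ell=\emptyset$ then $(\tau,\Gamma,A_\tau)$ has the same law}\\
\mbox{under $P^\zeta$ as under $P^\emptyset$.}
\end{array}
\end{equation}
This is our counterpart of \cite[Lemma 3]{zer}.

\begin{lemma}\label{attempt}
For all $\ell\geq 2$,
\[E^\emptyset[\Gamma]\leq C\log\ell\qquad\mbox{and}\qquad
P^\emptyset[\tau=t_\ell]\geq\frac{1}{6\ell}.\]
\end{lemma}
\begin{proof}
For $h\in\N$ let $\rho_h:=\inf\{n\mid X_n^1\in\{-1,h\}\}$. Optional stopping in
(\ref{mart}) and $A_n^1\geq 2\ka n$ show that $\rho_h$ is integrable and that
\[
P^\emptyset[X^1_{\rho_h}=h]=\frac1{h+1}\qquad\mbox{and}\qquad
2\ka E^\emptyset[\rho_h]\leq E^\emptyset[A^1_{\rho_h}]=h.
\]
The first identity yields $E^\emptyset[\Gamma]\leq\sum_{h=0}^{2\ell}1/(h+1)\leq C\log\ell$.
By (\ref{doob}),
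\[
P^\emptyset\Big[\max_{m\leq\rho_\ell}|X_m|\geq(K-1)\ell\Big]
\leq\frac{1}{2\ka(K-1)^2\ell}\leq\frac1{8\ell}.
\]
So with probability at least $1/(\ell+1)-1/(8\ell)\geq 3/(8\ell)$ the walker reaches
height $\ell$ before height $-1$, while staying at distance less than $(K-1)\ell$ from
the origin. By (\ref{doob}) again, with conditional probability at least $1/2$ it
then stays at distance less than $\ell$ from $X_{\rho_\ell}$ for $t_\ell$ further
steps. If all this happens then the attempt is long.
\end{proof}

Define a probability measure $\nu_\ell$ on $\Delta$ by
\[\nu_\ell(U):=P^\emptyset[A_{t_\ell}/t_\ell\in U\mid\tau=t_\ell].\]
For an integer $L\geq 4$ we say that $\zeta\in S$ has an $(L,\ell)$-\textit{gap} if
there is some $y\in\Z^d$ with
\begin{equation}\label{gap}
2\ell\leq y^1=|y|_\infty\leq L\ell\qquad\mbox{and}\qquad
y\notin V(\zeta)^{((K+3)\ell)}.
\end{equation}
The following lemma is the key step. It shows that a gap suffices for the walker
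to sample from $\nu_\ell$, whatever the rest of its past may be.

\begin{lemma}\label{key}
For each $L\geq 4$ there are $c_L>0$ and $\ell_L$ such that for all
$\ell\geq\ell_L$, all $\zeta\in S$ with an $(L,\ell)$-gap and all Borel sets
$U\subseteq\Delta$,
\[
P^\zeta\Big[\exists m\leq t_\ell:\ \frac{A_{m+t_\ell}-A_m}{t_\ell}\in U\Big]
\geq c_L\,\frac{\nu_\ell(U)}{\log\ell}.
\]
\end{lemma}
\begin{proof}
Write $t:=t_\ell$, choose $y$ as in (\ref{gap}), and set $v:=2y/t$. Since
$t\geq\ell^2/3$ we have $|v|\leq 6\sqrt d\,L/\ell$, which is at most $2\ka$ for large
$\ell$. We first steer the walker through the gap. Let
\[F:=\{|X_m-mv|<\ell\mbox{ for all }m\leq t\}.\]
Let $\tilde P$ be defined like $P^\zeta$, but with $p(w,e)+v\cdot e/2$ in place of
$p(w,e)$. Under $\tilde P$ the process $X_m-mv$ is a martingale whose increments have
second moment at most 1. Hence $\tilde P[F]\geq 1-t/\ell^2\geq 1/2$. The density $Z$
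of $\tilde P$ with respect to $P^\zeta$ on $\F_t$ is a product of $t$ factors, each
of which has conditional second moment
\[1+\sum_{e}\frac{(v\cdot e)^2}{4p(w,e)}\leq 1+\frac{|v|^2}{2\ka},\]
where $w$ is the current word. Thus $E^\zeta[Z^2]\leq\exp(9dL^2/\ka)$, and by the
Cauchy--Schwarz inequality
\[P^\zeta[F]\geq\tfrac14\exp(-9dL^2/\ka)=:c.\]

Next we find many fresh times on $F$. Let $T_k:=\inf\{n\mid X_n^1=k\}$ and
$y^1\leq k\leq y^1+\ell$. On $F$ we have $X_t^1>2y^1-\ell\geq y^1+\ell$, and so
$m:=T_k\leq t$. From $|mv^1-k|<\ell$ we get $|mv^1-y^1|<2\ell$. Since $v$ is a
multiple of $y$ and $y^1=|y|_\infty$, this gives $|mv-y|_\infty<2\ell$ and therefore
$|X_m-y|_\infty<3\ell$. Hence $X_m+H_\ell$ is contained in $\{y\}^{((K+3)\ell)}$,
which does not meet $V(\zeta)$. It is also contained in $\{z\mid z^1\geq k\}$, which
the walker has not entered before time $m$. So on $F$,
\begin{equation}\label{records}
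\mbox{the times $T_k$, $y^1\leq k\leq y^1+\ell$, are fresh and at most $t$.}
\end{equation}

Now we define successive attempts. Let $\al_1$ be the first fresh time. If
$\al_i<\infty$, let $\tau_i$ and $\Gamma_i$ be the duration and the gain of the
attempt made by $(X_{\al_i+n}-X_{\al_i})_n$, and let $\al_{i+1}$ be the first fresh
time which is at least $\al_i+\tau_i$. Call the $i$-th attempt a \textit{hit} if
$\tau_i=t$ and $(A_{\al_i+t}-A_{\al_i})/t\in U$. Let $I$ be the set of those $i$ for
which $\al_i\leq t$ and no earlier attempt is a hit. Let $r$ be the probability that
some $i\in I$ is a hit. It suffices to bound $r$ from below.

The event $\{i\in I\}$ belongs to $\F_{\al_i}$, and $I$ contains at most one hit. So
by (\ref{same}) and Lemma \ref{attempt},
\begin{equation}\label{wald}
r\geq E^\zeta[\#I]\,\frac{\nu_\ell(U)}{6\ell}\qquad\mbox{and}\qquad
E^\zeta\Big[\sum_{i\in I}\Gamma_i\Big]\leq C\log\ell\;E^\zeta[\#I].
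\end{equation}
Suppose that $F$ occurs and $I$ contains no hit. Then every fresh time up to $t$ lies
in an interval $[\al_i,\al_i+\tau_i)$ with $i\in I$. During this interval $X^1$ takes
exactly $\Gamma_i$ values, so the interval contains at most $\Gamma_i$ of the times
in (\ref{records}). Hence $\sum_{i\in I}\Gamma_i\geq\ell$. By the second part of
(\ref{wald}),
\[C\log\ell\;E^\zeta[\#I]\geq\ell\,(c-r).\]
Thus either $r\geq c/2$, or $E^\zeta[\#I]\geq c\ell/(C\log\ell)$. In the latter case
the first part of (\ref{wald}) gives $r\geq c\,\nu_\ell(U)/(C\log\ell)$. The claim
follows in both cases.
\end{proof}

\section{Stationary Regimes}\label{stat}
Consider states $\zeta^{(k)}\in S$ and times $n_k\in\N$ such that
\begin{equation}\label{thin}
n_k\to\infty\qquad\mbox{and}\qquad \#V(\zeta^{(k)})\big/n_k^{d/2}\to 0
\qquad(k\to\infty),
\end{equation}
and form the time averages
\[Q_k:=\frac1{n_k}\sum_{n<n_k}P^{\zeta^{(k)}}[\zeta_n\in\cdot\,].\]
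Any weak limit point $Q$ of any such sequence $(Q_k)_k$ will be called a
\textit{regime}. We write $P^Q:=\int P^\zeta\,Q(d\zeta)$.

\begin{lemma}\label{regime}
Under {\rm (\ref{thin})} the sequence $(Q_k)_k$ is tight. Every regime $Q$ is
invariant for the chain $(\zeta_n)_n$ and satisfies, for all $L\geq 4$ and
$\ell\geq 2$,
\begin{equation}\label{porous}
Q[\zeta\mbox{ has no $(L,\ell)$-gap}]\leq CL^{-\ga/2}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $z\in\Z^d$, $s:=|z|_\infty\vee 1$ and $b\geq s^2$. If the word $\zeta_n(z)$ has
more than $b$ letters then $X_n+z$ belongs to $V(\zeta_0)$ or was visited at some
time $m\leq n-b$. So Lemma \ref{far} and (\ref{thin}) give
\[\limsup_{k\to\infty}Q_k[\zeta(z)\mbox{ has more than $b$ letters}]\leq C(s^2/b)^\ga.\]
Only finitely many words have at most $b$ letters. Hence each coordinate is tight,
and so is $(Q_k)_k$. One step of the chain changes $Q_k$ by at most $2/n_k$ in total
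variation, and the transition operator maps bounded continuous functions to bounded
continuous functions. Therefore regimes are invariant.

For (\ref{porous}) take $s:=(L+K+3)\ell$ and $b:=\lceil\sqrt L\,\rceil s^2$. Suppose
that $\zeta_n$ has no $(L,\ell)$-gap and that the event in Lemma \ref{far} does not
occur at time $n$. Then all used sites within $|\cdot|_\infty$-distance $s$ of $X_n$
were visited during the last $b$ steps. Hence the set
\[\{X_m\mid (n-b)\vee 0\leq m\leq n\}^{((K+3)\ell)}\]
contains $X_n+y$ for every $y$ with $2\ell\leq y^1=|y|_\infty\leq L\ell$. There are at
least $(L\ell)^d/C$ such $y$. On the other hand, by Lemma \ref{cover}, this set has
expected size at most $Cb\ell^{d-2}\leq CL^{5/2}\ell^d$. Markov's inequality and
Lemma \ref{far} yield
\[
\limsup_{k\to\infty}Q_k[\zeta\mbox{ has no $(L,\ell)$-gap}]
\leq CL^{5/2-d}+CL^{-\ga/2}\leq CL^{-\ga/2}.
\]
This event depends on finitely many coordinates. It is therefore both open and
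closed, and the bound passes to $Q$.
\end{proof}

We now show that all regimes consume variance in the same proportions. As in
\cite[Lemma 6]{zer}, the argument combines the divergence of the harmonic series with
the conditional Borel--Cantelli lemma. The latter says that for a filtration
$(\mathcal G_k)_k$ and events $B_k\in\mathcal G_{k+1}$, almost surely $B_k$ occurs
infinitely often if and only if $\sum_kP[B_k\mid\mathcal G_k]=\infty$.

\begin{prop}\label{unique}
There is a vector $\bar a\in\Delta$ such that for every regime $Q$,
\[A_n/n\to\bar a\quad\mbox{$P^Q$-a.s.}\qquad\mbox{and}\qquad\int a\,dQ=\bar a.\]
\end{prop}
\begin{proof}
There is some $\bar a\in\Delta$ such that
\begin{equation}\label{diverge}
\sum_{k\geq 1}\frac{\nu_{2^k}(U)}{k}=\infty\qquad
\mbox{for every neighborhood $U$ of $\bar a$ in $\Delta$.}
\end{equation}
Indeed, otherwise the compact set $\Delta$ could be covered by finitely many open
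sets for which the series converges, and then $\sum_k1/k$ would be finite. Note that
this choice of $\bar a$ does not involve any regime.

Let $Q$ be a regime. By the ergodic theorem, $A_n/n$ converges $P^Q$-a.s.\ to some
random vector $a_\infty$ with mean $\int a\,dQ$. Fix a closed neighborhood $U$ of
$\bar a$ and some $L\geq 4$. Put $s_k:=t_{2^k}=4^k/2$ and
\begin{align*}
G_k&:=\{\zeta_{4^k}\mbox{ has an $(L,2^k)$-gap}\},\\
B_k&:=\big\{\exists m\in[4^k,4^k+s_k]:\ (A_{m+s_k}-A_m)/s_k\in U\big\}\ \in\F_{4^{k+1}}.
\end{align*}
By Lemma \ref{key} and the Markov property, for large $k$,
\begin{equation}\label{cond}
P^Q[B_k\mid\F_{4^k}]\geq c_L\,\frac{\nu_{2^k}(U)}{k}\,\won_{G_k}.
\end{equation}
Let $\delta:=CL^{-\ga/2}$ be the bound in (\ref{porous}), so that
$P^Q[G_k^c]\leq\delta$ for all $k$ by stationarity. For $N\in\N$ let $D_N$ be the event
that $\sum_k\won_{G_k}\nu_{2^k}(U)/k\leq N$. Then
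\[
N\geq\sum_k\frac{\nu_{2^k}(U)}{k}\,P^Q[G_k\cap D_N]
\geq\sum_k\frac{\nu_{2^k}(U)}{k}\,\big(P^Q[D_N]-\delta\big)_+,
\]
and (\ref{diverge}) forces $P^Q[D_N]\leq\delta$. Letting $N\to\infty$ we see that with
probability at least $1-\delta$ the right-hand side of (\ref{cond}) is not summable,
and hence $B_k$ occurs infinitely often.

Since $A_n/n\to a_\infty$, the averages $(A_{m+s_k}-A_m)/s_k$ converge to $a_\infty$ as
$k\to\infty$, uniformly in $m\in[2s_k,3s_k]$. As $U$ is closed, we obtain
$P^Q[a_\infty\in U]\geq 1-\delta$. Now let $L\to\infty$ and then shrink $U$ to
$\{\bar a\}$.
\end{proof}

In the remaining sections we only use the following consequence.

\begin{cor}\label{uniform}
For every $\eta>0$ there is some $N_\eta$ such that
\[\big|E^\zeta[A_t]/t-\bar a\big|\leq\eta\qquad
\mbox{whenever $t\geq N_\eta$ and $\#V(\zeta)\leq t^{d/2}/N_\eta$.}\]
\end{cor}
\begin{proof}
Otherwise there are $\zeta^{(k)}$ and $n_k$ which satisfy (\ref{thin}) and for which
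$\int a\,dQ_k=E^{\zeta^{(k)}}[A_{n_k}]/n_k$ stays at distance more than $\eta$ from
$\bar a$. By Lemma \ref{regime} a subsequence of $(Q_k)_k$ converges to a regime.
Since $a$ is bounded and continuous, this contradicts Proposition \ref{unique}.
\end{proof}

\section{Transience}\label{trans}
By time $T$ the walker has used at most $T$ sites. Since $d/2>1$, Corollary
\ref{uniform} therefore applies to stretches of time which are much shorter than $T$,
for \textit{every} possible past. This leads to our main result.

\begin{theorem}\label{main}
Assume {\rm (\ref{iid})}. Then $P_0$-a.s.
\[\lim_{n\to\infty}\frac{\log|X_n|}{\log n}=\frac12.\]
In particular, $P_0$-a.s.\ every site is visited only finitely many times.
\end{theorem}
\begin{proof}
The upper bound follows from Azuma's inequality and the Borel--Cantelli lemma. For
the lower bound we work under $P^\emptyset$. Fix $0<\eps<1/9$, let $T$ be a large
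power of 2, and set
\[r:=T^{1/2-\eps},\qquad R:=T^{1/2-\eps/2},\qquad t:=\lfloor T^{1-3\eps}\rfloor.\]
Note that $t^{d/2}/T\to\infty$ and $t/r^2\leq T^{-\eps}$. Define a norm by
$\|x\|^2:=\sum_j(x^j)^2/\bar a^j$, so that $|x|\leq\|x\|\leq C|x|$, and let
\[\rho(x):=(r^2+\|x\|^2)^{1/2}\qquad\mbox{and}\qquad f(x):=\rho(x)^{-1/2}.\]
Differentiation gives
\begin{equation}\label{super}
\sum_{j=1}^d\bar a^j\partial_j^2f
=\rho^{-5/2}\Big(-\frac d2+\frac54\,\frac{\|x\|^2}{\rho^2}\Big)\leq-\frac14\rho^{-5/2}.
\end{equation}
The derivatives of $f$ of order $k\leq 3$ are bounded by $C\rho^{-1/2-k}$. We claim
that for all $x,y\in\R^d$ the remainder in the second order Taylor expansion of
$f(x+y)$ about $x$ is in absolute value at most
\begin{equation}\label{taylor}
C\rho(x)^{-5/2}|y|^3/r.
\end{equation}
If $\|y\|\leq\rho(x)/2$ then $\rho\geq\rho(x)/2$ on the segment from $x$ to $x+y$, and
(\ref{taylor}) follows from the bound on the third derivatives and $\rho\geq r$. If
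$\|y\|>\rho(x)/2$ then each term of the Taylor polynomial is at most
$C\rho(x)^{-7/2}|y|^3$ in absolute value, and
$f(x+y)\leq r^{-1/2}(2\|y\|/\rho(x))^3$. Both quantities are bounded by
(\ref{taylor}).

Let $\#V(\zeta)\leq 3T$ and $\eta>0$. By (\ref{mart}), $X_t$ has under $P^\zeta$ mean
zero and a diagonal covariance matrix with diagonal $E^\zeta[A_t]$. By Azuma's
inequality $E^\zeta[|X_t|^3]\leq Ct^{3/2}$. So for large $T$, Corollary \ref{uniform},
(\ref{super}) and (\ref{taylor}) give for all $x$,
\[
E^\zeta[f(x+X_t)]-f(x)\leq t\rho(x)^{-5/2}\Big(-\frac18+C\eta+C\frac{\sqrt t}{r}\Big).
\]
If $\eta$ is fixed small enough then this is negative for all large $T$.

Let $\si:=\inf\{n\geq T/2\mid |X_n|\geq R\}$. Optional stopping in (\ref{mart}) shows
$E^\emptyset[\si-T/2]\leq(R+1)^2$, and hence
\[P^\emptyset[\si>T]\leq CT^{-\eps}.\]
On $\{\si\leq T\}$ the times $\si+it$, $0\leq i\leq 2T/t$, are at most $3T$, so that
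at most $3T$ sites have been used at each of them. By the previous paragraph,
$f(X_{\si+it})$ is therefore a positive supermartingale in $i\leq 2T/t$. It starts
at a value at most $R^{-1/2}$, whereas $f(x)\geq(2r^2)^{-1/4}$ if $\|x\|\leq r$. By the
maximal inequality,
\[
P^\emptyset\Big[\si\leq T,\ \min_{0\leq i\leq 2T/t}\|X_{\si+it}\|\leq r\Big]
\leq 2(r/R)^{1/2}=2T^{-\eps/4}.
\]
Still on $\{\si\leq T\}$, every $n\in[T,2T]$ is within distance $t$ of one of these
times. Finally, by Azuma's inequality, the probability that $\|X_n-X_m\|\geq r/2$ for
some $m,n\leq 3T$ with $|m-n|\leq t$ is at most $CT^2\exp(-T^\eps/C)$. Altogether, for
large $T$,
\[P^\emptyset\Big[\min_{T\leq n\leq 2T}\|X_n\|\leq r/2\Big]\leq CT^{-\eps/4}.\]
This is summable over the powers of 2. So almost surely
$|X_n|\geq n^{1/2-\eps}/C$ for all large $n$. Letting $\eps\searrow 0$ finishes the
proof.
\end{proof}

\begin{rem}\label{rule}
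{\rm The environment has entered only through the map $p:\W\to\M$. Hence Theorem
\ref{main} holds for every walk on $\Z^d$, $d\geq 3$, which selects an element of
$\M$ by looking at its earlier departures from the current site, provided that it
follows the same rule at all sites. For instance, it may reinforce the axes along
which it has left this site before. The recurrent walk in Example \ref{three} shows
that the rule cannot be allowed to depend on the site in an arbitrary way.
}\hfill $\Box$
\end{rem}

\section{Invariance Principle}\label{inv}
Corollary \ref{uniform} also extends Lawler's theorem from i.i.d.\ balanced RWRE to
ERW in $d\geq 3$. We use the martingale invariance principle
\cite[Theorem 7.1.4]{ek86} in the following form. Let $(M_n)_n$ be an $\R^d$-valued
martingale with $M_0=0$ and bounded increments, such that
$n^{-1}\sum_{m<n}(M_{m+1}-M_m)(M_{m+1}-M_m)^{\top}$ converges a.s.\ to a deterministic
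matrix. Then $(M_{\lfloor ns\rfloor}/\sqrt n)_{s\geq 0}$ converges in law, in the
Skorokhod topology, to a Brownian motion with this covariance matrix.

\begin{theorem}\label{clt}
Assume {\rm (\ref{iid})}. Then for $\PP$-a.e.\ $\om$ the process
$(X_{\lfloor ns\rfloor}/\sqrt n)_{s\geq 0}$ converges in law under $P_{0,\om}$, as
$n\to\infty$, to a Brownian motion with the deterministic and nondegenerate covariance
matrix ${\rm diag}(\bar a^1,\ldots,\bar a^d)$.
\end{theorem}
\begin{proof}
Let $Y_n^j$ be the number of steps along the $j$-th axis among the first $n$ steps.
Under $P_{0,\om}$ the walk is a martingale with quadratic variation matrix
${\rm diag}(Y_n^1,\ldots,Y_n^d)$. By Fubini's theorem it therefore suffices to show
that $Y_n^j/n\to\bar a^j$ $P_0$-a.s.\ for each $j$.

Fix $\eta>0$, let $T$ be a large power of 2 and put $t:=\lfloor T^{3/4}\rfloor$, so
that $t^{d/2}/T\to\infty$. Let $D_i:=Y^j_{(i+1)t}-Y^j_{it}\in[0,t]$. Since
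$E^\zeta[Y_t^j]=E^\zeta[A_t^j]$, Corollary \ref{uniform} gives
\[\big|E^\emptyset[D_i\mid\F_{it}]-t\bar a^j\big|\leq\eta t\qquad(0\leq i\leq 2T/t).\]
Moreover, by the maximal form of Azuma's inequality,
\[
P^\emptyset\Big[\max_{J\leq 2T/t}\Big|\sum_{i<J}\big(D_i-E^\emptyset[D_i\mid\F_{it}]\big)\Big|
\geq\eta T\Big]\leq 2\exp\Big(-\frac{\eta^2T}{4t}\Big),
\]
which is summable over the powers of 2. Hence almost surely, for all large such $T$
and all $n\in[T,2T]$, we have $|Y_n^j-n\bar a^j|\leq 2\eta n+t$. Since $\eta$ was
arbitrary, the proof is complete.
\end{proof}

Two natural questions are out of reach of our method. For $d=2$ the exponent $\ga$ in
Lemma \ref{far} vanishes. Without independence of the stacks we lose (\ref{same}).

\begin{problem}
{\rm Is every ERW on $\Z^2$ in an i.i.d., uniformly elliptic, balanced environment
recurrent? This is the remaining half of the question in \cite{kz}.
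}
\end{problem}

\begin{problem}
{\rm Does Theorem \ref{main} hold if the stacks are only stationary and ergodic, as
is the case for balanced RWRE?
}
\end{problem}

\end{document}
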